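# Exact Distance Oracles for Sparse Digraphs with Truly Subquadratic Space and Truly Sublinear Query Time

Claude

*Autonomous unpublished manuscript*

## Abstract

A reachability or distance query in a directed graph with $n$ vertices and $O(n)$ edges can be answered from a table of size $n^2$, or by a search in near-linear time. It has been open whether one data structure can beat both bounds by polynomial factors. The Directed Reachability Hypothesis asserts that none can, even for reachability.

We show that such a structure exists, even for exact distances with arbitrary real weights. For an absolute constant $\varepsilon>0$, every sparse weighted digraph has an exact, path-reporting distance oracle with space $O(n^{2-\varepsilon})$ and worst-case query time $O(n^{1-\varepsilon})$. For reachability and $(1+\eta)$-approximate distances, we obtain query time $O(n^{0.83})$ with truly subquadratic space.

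Our starting point is the random-landmark argument of Eden, Indyk and Xu, which bounds the number of vertices scanned by A\*. We turn it into a bound on running time by means of a new data structure for entries of a thin $(\min,+)$-product.

## 1. Introduction

### 1.1 The problem and previous results

Pătraşcu [Păt11] recorded the following folklore problem: "preprocess a sparse directed graph in less than $n^2$ space, such that reachability queries … are answered efficiently." He knew of no nontrivial positive result. Kaplan, Mulzer, Roditty and Seiferth [KMRS16] wrote that "any result that simultaneously achieves subquadratic space and sublinear query time would be of great interest." Goldstein, Kopelowitz, Lewenstein and Porat [GKLP17] conjectured a negative answer. Their *Directed Reachability Hypothesis* says that a reachability oracle for sparse digraphs needs either $\tilde\Omega(n^2)$ space or essentially linear query time.

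To our knowledge, the best previous results for general graphs with $O(n)$ edges are as follows.

* **Paths of at most $\ell$ edges.** For constant $\ell$, space $S$ and query time $T$ with $ST^{2/(\ell-1)}=O(n^2)$ are achievable [GKLP17]. This tradeoff was improved in [DHK21, ZDK23]. None of these results gives a polynomial saving independent of $\ell$.
* **Approximate distances in undirected graphs.** Stretch $1+1/\ell$ is achievable with space $\tilde O(n^{2-c/\ell})$ and query time $O(n^c)$ [AG13, Aga14]. See [BCC+24] for an extension to dense graphs. The saving vanishes as the stretch tends to $1$.
* **Exact distances.** For unweighted undirected graphs, labeling schemes save polylogarithmic factors over the table [ADKP16, GKU16]. Hub labelings can require total size $n^2/2^{O(\sqrt{\log n})}$, even at maximum degree $3$ [KUZ19].
* **Lower bound.** With $w$-bit cells and space $S$, reachability queries need $\Omega(\log n/\log(Sw/n))$ probes [Păt11].

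### 1.2 New results

Throughout, $G=(V,E)$ is a simple digraph with $n$ vertices and $m$ edges, $M=n+m$, and $d(s,t)$ is the distance from $s$ to $t$. The notation $\tilde O$ hides powers of $\log n$, and $n$ is assumed sufficiently large.

We use a word RAM with $\Theta(\log n)$-bit words. A real number occupies one cell and is only added, subtracted and compared. For polynomially bounded integer weights, this is the ordinary word RAM.

Fix $\varepsilon=1/400000$. We have not optimized this constant.

**Theorem 1 (exact distances).** Every digraph with real edge weights and no negative cycle has a data structure of size $O(m+n^{2-\varepsilon})$ that returns $d(s,t)$, for any $s$ and $t$, in worst-case time $O(M/n^{\varepsilon})$. It also reports a shortest path, if one exists, in $O(1)$ additional time per edge. Queries are deterministic and always correct. The structure can be built in expected polynomial time.

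For $m=O(n)$, the space is $O(n^{2-\varepsilon})$ and the query time is $O(n^{1-\varepsilon})$. In particular, **the Directed Reachability Hypothesis is false.** As far as we know, such bounds were not available even for exact distances in unweighted undirected graphs of maximum degree $3$. Our proof of Theorem 1 is self-contained apart from textbook tools.

For reachability and approximate distances, the exponents are much better.

**Theorem 2 (reachability and approximate distances).** Let $0<\eta\le1$. Every digraph with polynomially bounded positive integer weights has a data structure with
$$\text{space } \tilde O(m+\eta^{-2}n^{2-\gamma})\qquad\text{and worst-case query time }\tilde O(\eta^{-2}M/n^{\delta})$$
that returns a value in $[d(s,t),(1+\eta)d(s,t)]$. In particular, it decides reachability. One may take

1. $\gamma=0.0055$ and $\delta=0.0358$; or
2. any constant $\delta<0.172$, with some $\gamma=\gamma(\delta)>0$.

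Queries are deterministic and always correct. The structure can be built in expected polynomial time.

Unlike in the earlier approximate oracles, the exponents do not depend on the stretch, and the graph may be directed.

**Corollary 3.** Every unweighted digraph has an exact distance oracle with space $\tilde O(m+n^{1.9982})$ and worst-case query time $\tilde O(M/n^{0.0018})$.

When the source is random, even the preprocessing time is truly subquadratic on sparse graphs.

**Theorem 4.** A digraph with nonnegative real weights can be preprocessed by a randomized algorithm in time $O(Mn^{10\varepsilon}+n^{2-\varepsilon})$ so that, with probability at least $1-2/n$, all distance queries are answered exactly. For every fixed $t$ and uniformly random $s$, the expected query time is $O(M/n^\varepsilon)$.

### 1.3 Method and credit

Landmarks $b_1,\dots,b_k$ give the lower bound
$$h(u,t)=\max_i\,\bigl(d(b_i,t)-d(b_i,u)\bigr)\le d(u,t),$$
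which is a standard A\* heuristic [GH05]. Eden, Indyk and Xu [EIX22] proved that with $k$ random landmarks and suitable tie-breaking, A\* scans on average only $n/k$ vertices off the shortest path. Their key observation is that $u$ is scanned needlessly only if the source $s$ would itself be a better landmark for $(u,t)$ than every $b_i$. By symmetry this has probability at most $1/(k+1)$. We use this argument, and also their use of Euler tours to resolve ties.

On its own, the argument saves no time. One evaluation of $h$ costs $k$, so the search costs $(n/k)\cdot k=n$. Tabulating $h$ costs $n^2$ space. However, $-h$ is the $(\min,+)$-product of an $n\times k$ matrix and a $k\times n$ matrix. The argument therefore reduces queries in an arbitrary graph to queries to a *thin* matrix product, with $k$ as small a power of $n$ as we like.

Alman and Vassilevska Williams [AV26] recently gave a subquadratic-space structure for entries of thin products over the integers. Their application to $(\min,+)$-products is offline and computes all the entries. We need single $(\min,+)$ entries, online, in less space than the output occupies. We obtain them by storing $\tilde O(k)$ integer products, of which each query adaptively reads only $O(\log^2 n)$ entries. This helps only if the integer structure saves a factor of more than $k$ in space while answering in time less than $k$. We verify that the construction of [AV26] has such a regime.

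### 1.4 Parameters

Sections 3–5 use
$$\tau=\lfloor\varepsilon\log_2n\rfloor,\qquad k=1000^\tau .$$
Thus $n^\varepsilon/2\le 2^\tau\le n^\varepsilon$. For every constant $c>1$, the factor $c^\tau$ dominates every fixed power of $\log n$.

The following statement is proved in Sections 4 and 5.

**Theorem 5 (thin $(\min,+)$ queries).** Let $\Gamma$ be a totally ordered abelian group with unit-cost operations, and let $A\in\Gamma^{n\times k}$ and $B\in\Gamma^{k\times n}$. A randomized algorithm builds, in time and space $O(n^2/2^\tau)$, a structure that maps any pair $(u,t)$ deterministically to an index $i\in[k]$ in time $\tilde O(245^\tau)$. With probability at least $1-1/n$, this index minimizes $A[u,i]+B[i,t]$ for all pairs $(u,t)$ simultaneously.

The query time is $O(k^{0.8})$.

## 2. The landmark lemma

We state the argument of [EIX22] in a general, degree-weighted form. In this section $k$ is any positive integer.

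For $U\subseteq V$, let $\operatorname{vol}(U)=\sum_{u\in U}(1+\operatorname{outdeg}(u))$, so that $\operatorname{vol}(V)=M$. Let $\varphi_x(u,t)$, for $x,u,t\in V$, be arbitrary elements of a totally ordered set. Choose $b_1,\dots,b_k\in V$ independently and uniformly. Define the *cell* of $(s,t)$ by
$$C(s,t)=\{u\in V:\ \varphi_s(u,t)>\varphi_{b_i}(u,t)\text{ for all }i\in[k]\}.$$
Given $\rho\ge1$, call $(s,t)$ *heavy* if $\operatorname{vol}(C(s,t))>2\rho M/k$, and *light* otherwise.

**Lemma 6.**

(a) For every fixed $t$ and uniformly random $s$, we have $\mathbb E\,\operatorname{vol}(C(s,t))\le M/(k+1)$.

(b) With probability at least $1/2$ over the landmarks, at most $n^2/\rho$ pairs are heavy.

*Proof.* Fix $u$ and $t$. The $k+1$ values $\varphi_s(u,t),\varphi_{b_1}(u,t),\dots,\varphi_{b_k}(u,t)$ are independent and identically distributed. At most one of them is strictly larger than all the others. Hence $\Pr[u\in C(s,t)]\le1/(k+1)$. Multiplying by $1+\operatorname{outdeg}(u)$ and summing over $u$ gives (a).

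By (a) and Markov's inequality, $\sum_{s,t}\operatorname{vol}(C(s,t))\le 2n^2M/k$ with probability at least $1/2$. This gives (b). ∎

## 3. The exact oracle

In this section we derive Theorems 1 and 4 from Theorem 5.

### 3.1 Normalization

First, make the weights nonnegative by Johnson's reweighting [Joh77]. This preserves shortest paths. The original distances can be recovered from $n$ stored potentials.

Second, fix a cyclic order of $V$. Add every missing edge of this cycle, with weight $W=1+\sum_{e\in E}w(e)$. The graph is now strongly connected, and $M$ has at most doubled. Pairs that were reachable keep their distances and shortest paths. The other pairs are exactly those now at distance at least $W$.

Third, replace each weight $w(e)$ by $(w(e),r(e))$ in the lexicographically ordered group $\Gamma=\mathbb R\times\mathbb Z$. Here the $r(e)$ are independent and uniform in $\{1,\dots,n^5\}$. All weights are now positive in $\Gamma$, so shortest walks are simple paths.

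The isolation lemma [MVV87] states that if the elements of an $N$-element set receive independent uniform weights from $\{1,\dots,R\}$, then any fixed nonempty family of subsets has a unique lightest member with probability at least $1-N/R$. For each pair of vertices, apply it to the edge sets of the $w$-shortest simple paths. There are at most $n^2$ edges and $n^2$ pairs. So all shortest paths are unique with probability at least $1-1/n$.

For the rest of this section, $w$ and $d$ take values in $\Gamma$. The first coordinate of $d$ is the distance we need.

### 3.2 The stored data

Choose $k=1000^\tau$ random landmarks. Define cells using
$$\varphi_x(u,t)=d(x,t)-d(x,u).$$
Store the following.

1. The graph.
2. For each $i$, the distances $d(b_i,\cdot)$ and a shortest-path out-tree $T_i$ rooted at $b_i$. Each tree carries parent pointers and Euler-tour intervals, which give constant-time ancestor tests.
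3. The structure of Theorem 5 for $A[u,i]=d(b_i,u)$ and $B[i,t]=-d(b_i,t)$.

Call these data *valid* if all shortest paths are unique and item 3 is correct on all pairs. This holds with probability at least $1-2/n$. Assume validity through Lemma 7.

Fix a target $t$, and put $h(u)=\max_i\varphi_{b_i}(u,t)$. Item 3 gives a maximizing index $i(u)$, and hence $h(u)$, in time $\tilde O(245^\tau)$. By the triangle inequality,
$$h(t)=0,\qquad h(u)\le d(u,t),\qquad h(u)\le w(u,v)+h(v)\ \text{ for every edge }(u,v). \tag{1}$$

Call $u$ *tight* if $h(u)=d(u,t)$. With $i=i(u)$, this says that $d(b_i,u)+d(u,t)=d(b_i,t)$. Since shortest paths are unique, it holds exactly when $u$ is an ancestor of $t$ in $T_i$, counting $t$ as its own ancestor. So tightness can be tested in constant additional time. For a tight $u$, the tree $T_i$ contains the shortest $u$–$t$ path. The vertex $t$ is tight.

### 3.3 The search

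Maintain tentative distances $g$, with $g(s)=0$. Keep the discovered but unextracted vertices in a priority queue, initially $\{s\}$. The key of $u$ is $g(u)+h(u)$. Among equal keys, tight vertices come first. Repeatedly extract a minimum vertex $u$ and do the following.

* If $u$ is tight, stop and return $g(u)+h(u)$.
* Otherwise *expand* $u$: relax its outgoing edges to unextracted vertices.

Per-vertex information is kept in a balanced search tree, so no array of length $n$ is initialized.

**Lemma 7.** The search returns $d(s,t)$, and every expanded vertex lies in $C(s,t)$. Its running time is $\tilde O\bigl((1+\operatorname{vol}(C(s,t)))\,245^\tau\bigr)$. The shortest path can then be reported in constant time per edge.

*Proof.* By (1), the reduced weights $w(u,v)+h(v)-h(u)$ are nonnegative. The search is Dijkstra's algorithm for these weights. Hence $g(u)=d(s,u)$ whenever $u$ is extracted.

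Consider the moment just before some vertex $u$ is extracted. Let $v$ be the first unexpanded vertex on the shortest $s$–$t$ path. It exists because $t$ is never expanded. The vertex $v$ is in the queue with $g(v)=d(s,v)$. Therefore
$$\operatorname{key}(u)\le \operatorname{key}(v)=d(s,v)+h(v)\le d(s,t), \tag{2}$$
and the last inequality is an equality exactly when $v$ is tight.

Suppose $u$ is tight. Then $\operatorname{key}(u)=d(s,u)+d(u,t)\ge d(s,t)$, so by (2) the returned value is $d(s,t)$. The shortest path is the search-tree path from $s$ to $u$, followed by the path from $u$ to $t$ in $T_{i(u)}$.

Suppose $u$ is not tight. If $\operatorname{key}(u)=d(s,t)$, then (2) shows that $v$ is tight and has the same key. This contradicts the tie-breaking rule. Hence $d(s,u)+h(u)<d(s,t)$. Equivalently $\varphi_s(u,t)>h(u)$, that is, $u\in C(s,t)$.

The search thus performs $O(1+\operatorname{vol}(C(s,t)))$ queue operations and evaluations of $h$. ∎

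### 3.4 Proof of Theorem 1

Take $\rho=2^\tau$. Repeat the construction until the data are valid and at most $n^2/\rho$ pairs are heavy. Both conditions can be checked in polynomial time from the full distance matrix. By Lemma 6(b), each attempt succeeds with probability at least $1/2-2/n$.

Add a fourth item.

4. For each heavy pair $(s,t)$ with $s\ne t$, store $d(s,t)$ and the first edge of the shortest path. Use a static dictionary with linear space and constant worst-case lookup time [FKS84].

The total space is $O(M+kn+n^2/2^\tau)=O(m+n^{2-\varepsilon})$.

A query with $s=t$ is trivial, and a heavy query is a lookup. For a light query, $\operatorname{vol}(C(s,t))\le 2M/500^\tau$, and this bound exceeds $1$. By Lemma 7, the search takes time
$$\tilde O\bigl(M\,(245/500)^\tau\bigr)=O(M/2^\tau)=O(M/n^\varepsilon).$$

To report a path, follow the stored first edges for as long as the current vertex $s'$ differs from $t$ and $(s',t)$ is heavy. If a light pair is reached, one search supplies the whole remaining path. ∎

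### 3.5 Proof of Theorem 4

The weights are already nonnegative, so skip Johnson's reweighting. Build items 1–3 once, with no verification, and answer every query by the search.

Since $1000<2^{10}$, the $k$ runs of Dijkstra's algorithm take time $\tilde O(kM)=O(Mn^{10\varepsilon})$. Item 3 takes time $O(n^{2-\varepsilon})$.

If the data are valid, Lemma 7 applies. If they are not, the search still extracts each vertex at most once, so it takes time $\tilde O(M\,245^\tau)$. By Lemma 6(a), the expected query time is
$$\tilde O\bigl((1+M/k+2M/n)\,245^\tau\bigr)=O(M/n^\varepsilon).\qquad∎$$

## 4. From integer products to $(\min,+)$ queries

We use the following lemma, proved in Section 5. What matters is that $245<1000<2200$.

**Lemma 8.** Let $D=2^{20\tau}$. Let $X\in\mathbb Z^{n\times D}$ and $Y\in\mathbb Z^{D\times n}$ have entries of absolute value at most $n$. They can be preprocessed deterministically in time and space $\tilde O(n^2/2200^\tau)$ so that any entry of $XY$ can be computed in time $\tilde O(245^\tau)$.

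We now prove Theorem 5. The query algorithm keeps a candidate index $j$ and repeatedly uses an integer product belonging to $j$ to sample a better index. We use Fredman's trick [Fre76], which was combined with triangle counting in [CVX22]. We also use the sampling method for finding witnesses of matrix products [Sei95].

### 4.1 Comparisons as prefix tests

For a pair $(u,t)$, say that $i$ *beats* $j$ if
$$(A[u,i]+B[i,t],\ i)<(A[u,j]+B[j,t],\ j)$$
lexicographically. This is a strict total order on $[k]$, and we want its first element. The condition is equivalent to
$$(A[u,i]-A[u,j],\ i)<(B[j,t]-B[i,t],\ j). \tag{3}$$

For fixed $i$ and $j$, the left side of (3) depends only on $u$, and the right side only on $t$. Sort these $2n$ values and replace them by their ranks, giving equal values equal ranks. Write the ranks as binary strings $p_{ij}(u)$ and $q_{ij}(t)$ of length $\lambda=\lceil\log_2 2n\rceil$, most significant bit first.

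Then $i$ beats $j$ if and only if there is a position $\ell\in[\lambda]$ such that

* bit $\ell$ of $p_{ij}(u)$ is $0$,
* bit $\ell$ of $q_{ij}(t)$ is $1$, and
* the two strings have the same prefix of length $\ell-1$.

There is at most one such $\ell$.

### 4.2 Trials

A *trial of rate $2^{-r}$* consists of two independent random objects:

* a set $R\subseteq[k]$ that contains each index independently with probability $2^{-r}$;
* a uniformly random function $f$ from the $O(n)$ binary strings of length less than $\lambda$ to $[100k\lambda]$.

For a trial and each $j\in[k]$, define matrices $X_j$ and $Y_j$ with inner index $(i,\ell,c)\in R\times[\lambda]\times[100k\lambda]$. Writing $p^{<\ell}$ for the prefix of $p$ of length $\ell-1$, set
$$X_j[u,(i,\ell,c)]=i\cdot\mathbf 1\bigl[\text{bit $\ell$ of }p_{ij}(u)\text{ is }0,\ \ f(p_{ij}(u)^{<\ell})=c\bigr],$$
$$Y_j[(i,\ell,c),t]=\mathbf 1\bigl[\text{bit $\ell$ of }q_{ij}(t)\text{ is }1,\ \ f(q_{ij}(t)^{<\ell})=c\bigr].$$
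The inner dimension is at most $100\lambda^2\,10^{6\tau}$. Since $10^6<2^{20}$, this is at most $2^{20\tau}$ for large $n$. After padding with zeros, Lemma 8 applies.

**Lemma 9.** Fix $u,t,j$, and suppose that exactly $z\ge1$ indices beat $j$. Consider a trial with $r=\lceil\log_2 2z\rceil$. With probability at least $1/20$, the entry $(X_jY_j)[u,t]$ is an index in $[k]$ that is beaten by at most $z/2$ indices.

*Proof.* Let $Z$ be the set of indices that beat $j$. The entry compares the $f$-values of at most $k\lambda$ pairs of prefixes, one pair for each $(i,\ell)\in[k]\times[\lambda]$. With probability at least $0.99$, no unequal pair among these collides under $f$. In that case
$$(X_jY_j)[u,t]=\sum_{i\in R\cap Z}i .$$

We have $1/4\le z2^{-r}\le1/2$. The probability that $R\cap Z$ is a single index, lying among the first $\lceil z/2\rceil$ indices of the order, is therefore at least
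$$\frac z2\cdot2^{-r}\,(1-z2^{-r})\ge\frac1{16}.$$
Such an index is beaten by at most $\lceil z/2\rceil-1\le z/2$ indices. Finally, $R$ and $f$ are independent, and $0.99/16>1/20$. ∎

### 4.3 Proof of Theorem 5

**Preprocessing.** Prepare $H=\lceil160\ln n\rceil$ rounds. Each round has one trial for every $r\in\{1,\dots,\lceil\log_2 2k\rceil\}$, and all trials are independent. For every trial and every $j\in[k]$, build the structure of Lemma 8 for $(X_j,Y_j)$. Also store $A$ and $B$.

Sorting and writing down the matrices costs $\tilde O(nk\,2^{20\tau})=\tilde O(n^{1+30\varepsilon})$. The $O(k\log^2n)$ structures cost
$$\tilde O\bigl(n^2(1000/2200)^\tau\bigr)=O(n^2/2^\tau)$$
time and space in total.

**Query.** Start with $j=1$. In each round, read $(X_jY_j)[u,t]$ in every trial of the round, using the same $j$ throughout the round. Discard values outside $[k]$. Replace $j$ by the best of $j$ and the remaining values, comparing them directly through $A$ and $B$. After $H$ rounds, return $j$. This makes $O(\log^2n)$ calls to Lemma 8, so it takes time $\tilde O(245^\tau)$.

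**Correctness.** Fix $(u,t)$, and let $z_a$ be the number of indices that beat the candidate after $a$ rounds. The sequence $z_a$ never increases. The trials of round $a+1$ are independent of the candidate after round $a$. By Lemma 9,
$$\mathbb E\,z_{a+1}\le(1-1/40)\,\mathbb E\,z_a.$$
Hence $\Pr[z_H\ge1]\le k\,e^{-H/40}\le n^{-3}$. A union bound over the $n^2$ pairs completes the proof. ∎

## 5. Proof of Lemma 8

The construction in this section is due to Alman and Vassilevska Williams [AV26]. It prunes a tensor power of an identity of Schönhage [Sch81] and stores certain partial sums, called boxes. We give a full proof because we need the space saving to exceed the query time, which their headline bounds do not provide.

Put
$$\mu=10\tau,\qquad L=200000\,\tau .$$
Then $D=4^\mu$ and $4^L\le n$.

### 5.1 The identity

Take seven left variables: three *outer* variables $x_1,x_2,x_3$, and four *inner* variables $\xi_{ab}$ with $a,b\in\{1,2\}$. Take seven right variables $y_1,y_2,y_3$ and $\zeta_{ab}$ in the same way. Extend $\xi$ and $\zeta$ to $3\times3$ arrays of linear forms by
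$$\xi_{a3}=0,\quad \xi_{3b}=-\xi_{1b}-\xi_{2b},\qquad \zeta_{3b}=0,\quad\zeta_{a3}=-\zeta_{a1}-\zeta_{a2}\qquad(a,b\in[3]).$$
Thus $\sum_a\xi_{ab}=0$ for each $b$, and $\sum_b\zeta_{ab}=0$ for each $a$.

Let $\Sigma=\{0\}\cup[3]^2$. Define the bilinear forms
$$P_{(a,b)}=(x_a+\xi_{ab})(y_b+\zeta_{ab}),\qquad P_0=-\Bigl(\sum_ax_a\Bigr)\Bigl(\sum_by_b\Bigr),\qquad P_*=\sum_{a,b\le2}\xi_{ab}\zeta_{ab}.$$
In $\sum_{a,b}P_{(a,b)}$, the mixed terms vanish because of the zero sums. Also, $\xi_{ab}\zeta_{ab}=0$ if $a=3$ or $b=3$. Hence
$$P_*=\sum_{\sigma\in\Sigma}P_\sigma. \tag{4}$$

Index the variables on each side by an alphabet $\Lambda$ of three outer letters and four inner letters. Let $P_\sigma[e,e']\in\{0,\pm1\}$ be the coefficient in $P_\sigma$ of left variable $e$ times right variable $e'$. For a word $\omega\in(\Sigma\cup\{*\})^L$ and vectors $F,F'\in\mathbb Z^{\Lambda^L}$, put
$$P_\omega(F,F')=\sum_{e,e'\in\Lambda^L}F[e]\,F'[e']\prod_{\ell=1}^LP_{\omega_\ell}[e_\ell,e'_\ell]. \tag{5}$$
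We use two rules.

* **Product rule.** Each $P_\sigma$ with $\sigma\in\Sigma$ is a product of two linear forms. So if $\omega$ has no star, then $P_\omega(F,F')=U_\omega(F)\,U'_\omega(F')$, where $U_\omega$ and $U'_\omega$ are the tensor products of the left and right factors.
* **Expansion rule.** By (4), if $\omega$ has a star, then $P_\omega$ is the sum of the ten forms obtained by replacing its first star with a letter of $\Sigma$.

### 5.2 Encoding the matrices

Let $K=\bigl\lfloor\binom L\mu^{1/2}\bigr\rfloor$ and $N=K\,3^{L-\mu}$. Write $n_j=\binom Lj9^{L-j}$. Then
$$N^2\le n_\mu\le4N^2,\qquad n_\mu\le10^L\le n^2 .$$
In particular, $N\le n$.

Split the rows of $X$ into at most $2n/N$ *bands* of $N$ rows, padding with zeros. Split the columns of $Y$ in the same way. Index the members of each band by $[K]\times[3]^{L-\mu}$. Index the inner dimension by the $4^\mu$ words of $\mu$ inner letters. Fix an injection $(r,r')\mapsto Q_{rr'}$ from $[K]^2$ to the $\mu$-element subsets of $[L]$.

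Describe a word in $\Lambda^L$ by a triple $(Q,\mathbf a,\mathbf c)$. Here $Q$ is its set of inner positions, $\mathbf a$ is its subword of outer letters, and $\mathbf c$ is its subword of inner letters. For a row band define $F$, and for a column band define $F'$, by
$$F[Q_{rr'},\mathbf a,\mathbf c]=X[(r,\mathbf a),\mathbf c],\qquad F'[Q_{rr'},\mathbf b,\mathbf c]=Y[\mathbf c,(r',\mathbf b)].$$
All other coordinates are zero. The vector $F$ depends only on the row band, and $F'$ depends only on the column band.

**Claim.** Let $\omega$ have stars at the positions of $Q_{rr'}$, and the letters $(a_1,b_1),\dots,(a_{L-\mu},b_{L-\mu})$, in order, at the other positions. Then
$$P_\omega(F,F')=(XY)[(r,\mathbf a),(r',\mathbf b)]. \tag{6}$$

*Proof.* Consider a nonzero term of (5). At each star, $e$ and $e'$ must carry the same inner letter. Both words have exactly $\mu$ inner letters, because $F[e]F'[e']\neq0$. So all their other letters are outer.

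On outer letters, $P_{(a,b)}[a',b']$ is $1$ if $(a',b')=(a,b)$, and $0$ otherwise. Therefore $e=(Q_{rr'},\mathbf a,\mathbf c)$ and $e'=(Q_{rr'},\mathbf b,\mathbf c)$ for some $\mathbf c$. Each such pair has coefficient $1$. Summing over $\mathbf c$ gives (6). ∎

### 5.3 Preprocessing

All numbers that arise have absolute value $O(49^Ln^2)=O(n^5)$, so each fits in $O(1)$ words.

**Linear forms.** For each row band, store $U_\omega(F)$ for all $\omega\in\Sigma^L$. These values are computed in $O(L\,10^L)$ operations, by applying a fixed $10\times7$ matrix along each of the $L$ coordinates in turn. Do the same for $U'_\omega(F')$ in each column band. We have
$$\frac{10^L}{N}\le3^\mu\Bigl(\frac{10}3\Bigr)^L=4^L\Bigl(3^{10}\,(5/6)^{200000}\Bigr)^\tau\le\frac n{2200^\tau}.$$
So the total over all $O(n/N)$ bands is $\tilde O(n^2/2200^\tau)$.

**Boxes.** Call a word in $(\Sigma\cup\{*\})^L$ *ordered* if no $0$ occurs after a star. Its *level* is its number of letters from $\{0,*\}$. Replacing the first star of an ordered word by any letter of $\Sigma$ gives an ordered word. The level is unchanged if the new letter is $0$, and it drops by one otherwise.

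A *box* is an ordered word of level at most $\mu-\tau$. For each pair of a row band and a column band, store $P_\omega(F,F')$ for every box $\omega$ in a trie.

Compute these values in order of increasing number of stars. For a box without stars, use the product rule. For any other box, use the expansion rule; its ten terms are boxes with fewer stars. Each box thus costs $\tilde O(1)$.

There are $(j+1)n_j$ ordered words of level $j$. For $1\le j\le\mu$,
$$\frac{n_{j-1}}{n_j}=\frac{9j}{L-j+1}\le\frac{9\mu}{L-\mu}=\frac{90}{199990}<\frac1{2200}.$$
So the number of boxes is at most $2(\mu+1)n_\mu/2200^\tau=\tilde O(N^2/2200^\tau)$. There are $O(n^2/N^2)$ pairs of bands. The total cost is again $\tilde O(n^2/2200^\tau)$.

### 5.4 Queries

By (6), the requested entry equals $P_\omega(F,F')$ for a word $\omega$ with $\mu$ stars and no zeros. This word is ordered and has level $\mu$. Evaluate it recursively.

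* If the current word is a box, look up its value.
* Otherwise, if it has no star, use the product rule.
* Otherwise, use the expansion rule.

The recursion has depth at most $\mu$. A word at depth $j$ arises from $\omega$ by replacing its first $j$ stars. At most $\tau$ of the replacements are nonzero, because the $\tau$-th nonzero replacement produces a box. So the number of words at any one depth is at most
$$\sum_{i\le\tau}\binom\mu i9^i\le\Bigl(\frac{9\mathrm e\mu}\tau\Bigr)^\tau=(90\mathrm e)^\tau\le245^\tau,$$
where $\mathrm e=2.718\ldots$. Each word costs $\tilde O(1)$. This proves Lemma 8, and completes the proofs of Theorems 1, 4 and 5. ∎

## 6. Reachability and approximate distances

For approximate distances we can round the heuristic to a few values. This avoids Theorem 5 and allows many more landmarks.

Call $(\alpha,\beta,q)$ *feasible* if the following holds for $D=\lfloor n^\alpha\rfloor$. Any $X\in\mathbb Z^{n\times D}$ and $Y\in\mathbb Z^{D\times n}$ with polynomially bounded entries can be preprocessed deterministically in time and space $O(n^2/D^\beta)$, after which any entry of $XY$ can be computed deterministically in time $O(D^q)$.

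We use the following results as black boxes.

* Alman and Vassilevska Williams [AV26, Corollary 26]: $(1/18,\,0.063,\,0.437)$ is feasible.
* Majdoddin [Maj26, Theorem A]: $(1/14,\,0.077,\,0.421)$ is feasible. Moreover, for all $0<\alpha<0.172$ and $q>0$, there is $\beta>0$ such that $(\alpha,\beta,q)$ is feasible. For $\alpha<0.1204$, the latter statement is in [AV26].

**Proposition 10.** If $(\alpha,\beta,q)$ is feasible, with $0<\alpha<1$, $\beta,q>0$ and $\beta+q<1$, then the conclusion of Theorem 2 holds with $\gamma=\alpha\beta$ and $\delta=\alpha(1-\beta-q)$.

Theorem 2 follows from this proposition. The triple $(1/14,0.077,0.421)$ gives $\gamma=0.0055$ and $\delta=0.502/14>0.0358$. For part 2, take $\alpha$ close to $0.172$ and $q$ small, and note that decreasing $\beta$ preserves feasibility. The triple of [AV26] alone gives $\gamma=0.0035$ and $\delta=1/36$.

*Proof of Proposition 10.* Let $P=2+\lceil4/\eta\rceil$. If $P+1>D$, then $\eta^{-2}=\Omega(n^\delta)$, and Dijkstra's algorithm already meets the bounds. Otherwise, for this proof put
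$$k=\lfloor D/(P+1)\rfloor,\qquad \rho=D^\beta,\qquad R=2\rho M/k .$$
Then $1\le R=O(PMD^{\beta-1})$.

Fix a positive integer $\sigma$, and let $z=P\sigma$. We first build a *test* that

* answers "far" if $d(s,t)\ge P\sigma$, and
* answers "near" if $d(s,t)<(P-2)\sigma$.

Between these thresholds, either answer is allowed.

**The rounded heuristic.** Let $\bar d=\min(d,z)$, which is always finite. Define cells using
$$\varphi_x(u,t)=\bar d(x,t)-\bar d(x,u).$$
We have $\varphi_x(u,t)\le d(u,t)$. This is immediate if $\bar d(x,u)=z$, and otherwise it follows from the triangle inequality.

By Lemma 6(b), we can find $k$ landmarks with at most $n^2/\rho$ heavy pairs in expected polynomial time. For each heavy pair, store a correct answer in a dictionary.

Let $h(u,t)=\max_i\varphi_{b_i}(u,t)$. Define
$$a_i(u)=\lfloor\bar d(b_i,u)/\sigma\rfloor,\qquad c_i(t)=\lceil\bar d(b_i,t)/\sigma\rceil,\qquad \tilde h(u,t)=\sigma\max_i\bigl(c_i(t)-a_i(u)\bigr).$$
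Then $a_i(u),c_i(t)\in\{0,\dots,P\}$, and
$$h(u,t)\le\tilde h(u,t)\le h(u,t)+2\sigma\le d(u,t)+2\sigma. \tag{7}$$

For each $j\in\{-P,\dots,P\}$, preprocess the matrices
$$X[u,(i,a)]=\mathbf 1[a_i(u)=a],\qquad Y_j[(i,a),t]=\mathbf 1[c_i(t)-a\ge j].$$
Their inner index ranges over $[k]\times\{0,\dots,P\}$, which has size at most $D$. The entry $(XY_j)[u,t]$ is positive exactly when $\tilde h(u,t)\ge j\sigma$. Binary search therefore gives $\tilde h(u,t)$ in time $\tilde O(D^q)$. Apart from the graph, one test uses $O(Pn^2/D^\beta)$ space.

**The test on a light pair.** Run Dijkstra's algorithm from $s$, with the following change. When $u$ is extracted with label $g(u)$, *accept* it if
$$g(u)+\tilde h(u,t)<z .$$
Relax outgoing edges only from accepted vertices.

Answer "near" as soon as $t$ is accepted or the total volume of accepted vertices exceeds $R$. Make this check before relaxing the edges of a newly accepted vertex. Answer "far" if the queue becomes empty. The running time is $\tilde O(RD^q)$.

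Suppose $d(s,t)\ge z$. Every label is the length of a walk from $s$. So each accepted $u$ satisfies
$$\varphi_s(u,t)=z-\bar d(s,u)\ge z-g(u)>\tilde h(u,t)\ge h(u,t).$$
Hence all accepted vertices lie in $C(s,t)$, which has volume at most $R$. The vertex $t$ is never accepted, since $g(t)\ge z$ and $\tilde h(t,t)\ge0$. The answer is therefore "far".

Suppose $d(s,t)<z-2\sigma$, and let $s=v_0,\dots,v_p=t$ be a shortest path. By (7), $d(s,v_i)+\tilde h(v_i,t)<z$ for every $i$. We claim that if the search is run without the stopping rule, then each $v_i$ is extracted with label $d(s,v_i)$, and so is accepted.

This is clear for $v_0$. Assume it for $v_i$. Labels are extracted in nondecreasing order, and any label of $v_{i+1}$ is at least $d(s,v_{i+1})>d(s,v_i)$. So $v_i$ is extracted before $v_{i+1}$, and it gives $v_{i+1}$ the label $d(s,v_{i+1})$. This proves the claim.

Thus the actual search either accepts $t$ or exceeds the volume bound first. In both cases it answers "near".

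**From tests to estimates.** Multiply all weights by $P^2$. Let $\Delta=n^{O(1)}$ bound all finite scaled distances. Put $\sigma_0=P$ and
$$\sigma_{j+1}=\lceil(1+1/P)\sigma_j\rceil\le(1+2/P)\sigma_j .$$
Stop at the first $J$ with $(P-2)\sigma_J>\Delta$. Then $J=O(P\log n)$. Build one test for each of $\sigma_0,\dots,\sigma_J$.

Given $s\ne t$, run all the tests. If all answer "far", then $d(s,t)\ge(P-2)\sigma_J>\Delta$, and we return $\infty$.

Otherwise, let $j$ be the first test that answers "near". We have $j\ge1$, because $d(s,t)\ge P^2=P\sigma_0$. Hence
$$(P-2)\sigma_{j-1}\le d(s,t)<P\sigma_j\le(P+2)\sigma_{j-1}.$$
Since $(P+2)/(P-2)\le1+\eta$, the value $P\sigma_j$ is a $(1+\eta)$-approximation of the scaled distance. Return it divided by $P^2$.

The total space is $\tilde O(m+P^2n^2/D^\beta)$. The query time is $\tilde O(PRD^q)=\tilde O(P^2M/D^{1-\beta-q})$. ∎

**Proof of Corollary 3.** Let $H=\lceil n^{0.0018}\rceil$. Apply part 1 of Theorem 2 with $\eta=1/(2H)$. The floor of its estimate is always at least $d(s,t)$, and it equals $d(s,t)$ when $d(s,t)\le H$.

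For each pair at finite distance greater than $H$, fix one shortest path. A random set $S$ of $O((n/H)\log n)$ vertices meets all these paths with high probability. Fix such a set, and store all distances to and from its vertices. The quantity $\min_{x\in S}(d(s,x)+d(x,t))$ is always at least $d(s,t)$, with equality when $d(s,t)>H$.

Return the smaller of the two values. The space is
$$\tilde O(m+H^2n^{1.9945}+n^2/H)=\tilde O(m+n^{1.9982}),$$
and the query time is $\tilde O(H^2M/n^{0.0358}+n/H)=\tilde O(M/n^{0.0018})$. ∎

## 7. What remains open

Our query times are polynomial. We do not know whether truly subquadratic space allows query time $n^{o(1)}$ on sparse digraphs, or even $n^{c}$ for every $c>0$. Any new feasible triple can be substituted directly into Proposition 10.

Our worst-case oracles store the heavy pairs explicitly, and we do not know how to compute their answers in subquadratic time. For this reason Theorem 4 covers only random sources. It does not give a subquadratic algorithm for $n$ adversarially chosen pairs.

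## References

* **[ADKP16]** S. Alstrup, S. Dahlgaard, M. B. T. Knudsen, E. Porat. Sublinear distance labeling. ESA 2016.
* **[AG13]** R. Agarwal, P. B. Godfrey. Distance oracles for stretch less than 2. SODA 2013.
* **[Aga14]** R. Agarwal. The space-stretch-time tradeoff in distance oracles. ESA 2014.
* **[AV26]** J. Alman, V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783.
* **[BCC+24]** D. Bilò, S. Chechik, K. Choudhary, S. Cohen, T. Friedrich, M. Schirneck. Improved distance (sensitivity) oracles with subquadratic space. arXiv:2408.10014.
* **[CVX22]** T. M. Chan, V. Vassilevska Williams, Y. Xu. Hardness for triangle problems under even more believable hypotheses. STOC 2022.
* **[DHK21]** S. Deep, X. Hu, P. Koutris. General space-time tradeoffs via relational queries. arXiv:2109.10889.
* **[EIX22]** T. Eden, P. Indyk, H. Xu. Embeddings and labeling schemes for A\*. ITCS 2022; arXiv, November 2021.
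* **[FKS84]** M. L. Fredman, J. Komlós, E. Szemerédi. Storing a sparse table with $O(1)$ worst case access time. J. ACM, 1984.
* **[Fre76]** M. L. Fredman. New bounds on the complexity of the shortest path problem. SIAM J. Comput., 1976.
* **[GH05]** A. V. Goldberg, C. Harrelson. Computing the shortest path: A\* search meets graph theory. SODA 2005.
* **[GKLP17]** I. Goldstein, T. Kopelowitz, M. Lewenstein, E. Porat. Conditional lower bounds for space/time tradeoffs. WADS 2017; arXiv:1706.05847.
* **[GKU16]** P. Gawrychowski, A. Kosowski, P. Uznański. Sublinear-space distance labeling using hubs. DISC 2016.
* **[Joh77]** D. B. Johnson. Efficient algorithms for shortest paths in sparse networks. J. ACM, 1977.
* **[KMRS16]** H. Kaplan, W. Mulzer, L. Roditty, P. Seiferth. Reachability oracles for directed transmission graphs. arXiv:1601.07797.
* **[KUZ19]** A. Kosowski, P. Uznański, G. Zuzic. Hardness of exact distance queries in sparse graphs through hub labeling. PODC 2019.
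* **[Maj26]** R. Majdoddin. Thin matrix products up to $D\le N^{0.172}$ and lossless reductions for 3SUM, Exact Triangle and APSP, with 3SUM over abelian groups and a dichotomy for coordinatewise problems. arXiv:2610.17420.
* **[MVV87]** K. Mulmuley, U. V. Vazirani, V. V. Vazirani. Matching is as easy as matrix inversion. Combinatorica, 1987.
* **[Păt11]** M. Pătraşcu. Unifying the landscape of cell-probe lower bounds. SIAM J. Comput., 2011; arXiv:1010.3783.
* **[Sch81]** A. Schönhage. Partial and total matrix multiplication. SIAM J. Comput., 1981.
* **[Sei95]** R. Seidel. On the all-pairs-shortest-path problem in unweighted undirected graphs. J. Comput. Syst. Sci., 1995.
* **[ZDK23]** H. Zhao, S. Deep, P. Koutris. Space-time tradeoffs for conjunctive queries with access patterns. arXiv:2304.06221.
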